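\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{assumption}{Assumption}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\par\nopagebreak\noindent\ignorespaces}

\title{Isomorphism and entropy of recurrent random walks\\ via random time change}
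\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shift on the paths of a recurrent random walk preserves an infinite measure. We solve the isomorphism problem for these shifts when the variance is finite and the walk lives on a lattice or has a density bounded below on a ball. Dimension and period form a complete invariant, and the determinant of the covariance fixes the normalization of the measure. This removes the extra moment conditions of Aaronson--Keane and Aaronson--Liggett--Picco, and the second moment is also necessary. For stable laws of index in $(1,2)$ the analogous statement is false: we find a continuum of pairwise non-isomorphic walks with asymptotically equal step probabilities. We then show that a recurrent Markov shift has a factor of finite Krengel entropy if and only if the return time to a state has finite Shannon entropy. In particular, the simple random walk on $\ZZ^2$ has no such factor and is not quasi-finite, which answers a question of Aaronson and Park. All three results come from state-dependent random time changes.
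\end{abstract}

\section{Introduction}
\subsection{Background and literature review}
Let $(Y_n)_{n\in\ZZ}$ be i.i.d.\ with law $\mu$ on $\ZZ^d$ or $\RR^d$, and let $X_0$ be distributed according to counting measure or Lebesgue measure, independently of the $Y_n$. The relations
\begin{align}\label{eq:walk}
X_n-X_{n-1}\ =\ Y_n\,,\qquad n\in\ZZ\,,
\end{align}
define an infinite measure $m$ on the space of paths, and the shift $T$ preserves $m$. For recurrent walks these shifts are basic examples of infinite ergodic theory \cite{A97}, much as Bernoulli shifts are in finite measure. Bernoulli shifts are classified by entropy \cite{O}. It is natural to ask how random walks are classified, and what remains of entropy theory for them.

Aaronson \cite{A77} showed that the order of growth of the Green function is an isomorphism invariant. In the other direction, Aaronson and Keane \cite{AK} proved that all aperiodic recurrent walks on $\ZZ$ with a finite seventh moment are isomorphic, and they obtained an analogous result on $\ZZ^2$. Their method is based on an equivalence relation between renewal sequences. Aaronson, Liggett and Picco \cite{ALP} weakened the moment condition to
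\begin{align}\label{eq:ALP}
\EE\Big[|Y_1|^2\sqrt{\log^+|Y_1|}\Big]\ <\ \infty\,.
\end{align}
The Green function, however, has its usual order of growth as soon as the variance is finite. This leaves the question whether finite variance is enough. To our knowledge \eqref{eq:ALP} has not been improved.

Entropy in infinite measure was introduced by Krengel \cite{Kr}. Much of the theory requires the transformation to be \emph{quasi-finite}, which means that the return time to some set of finite positive measure has finite Shannon entropy. For example, the entropies of Krengel, Parry and Poisson agree in this case \cite{JMRR}, but not in general \cite{JR}. Transformations that are not quasi-finite were built by cutting and stacking in \cite{AP,JR}. Aaronson and Park \cite[Section~3, remarks after Proposition~3.1]{AP} left open whether the simple random walk on $\ZZ^2$ is quasi-finite, and whether it has any factor of finite entropy. The growth of the Green function alone does not decide this, since they construct a quasi-finite Markov shift that returns even more rarely than the planar walk \cite[Example~3.2]{AP}.

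\subsection{Motivation and contribution of this work}
Our time changes resemble a construction from extreme value theory. Scheffel \cite{S} runs L\'evy particles on a clock whose speed depends on the state through a mass function $\alpha$, and shows that the infinite invariant measure is then multiplied by $\alpha$. Thus $\alpha$ is a free parameter that alters the dependence in time and keeps stationarity. In \cite{S} this freedom produces new max-infinitely divisible processes.

We use an analogous freedom to compare given processes. We work in discrete time, where the construction goes back to Kakutani \cite{Ka}, and we allow $\alpha$ to vanish and to depend on the whole path. To prove that two walks are isomorphic, we choose a mass function for each of them so that the time changes coincide. To prove negative results, we find quantities that no choice of mass function can remove. This gives the following.
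\begin{enumerate}
\item Recurrent walks with finite variance are isomorphic if and only if they have the same dimension and period, and no walk of that dimension with infinite variance is isomorphic to them (Theorem~\ref{thm:iso}). The theorem also covers walks with a density. For instance, Brownian motion observed at integer times is isomorphic to the lazy simple random walk.
\item This is not a consequence of the local limit theorem. For every $\gamma\in(1,2)$ there is a continuum of symmetric walks with $\mu(k)\sim|k|^{-1-\gamma}/10$, no two of which have a common extension (Theorem~\ref{thm:stable}).
\item A recurrent Markov shift is quasi-finite if and only if it has a factor of finite entropy, and this holds if and only if the return time to a state has finite entropy (Theorem~\ref{thm:entropy}). For planar walks these properties fail (Theorem~\ref{thm:planar}), so both parts of the question of Aaronson and Park have a negative answer.
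\end{enumerate}
For lattice walks, the reduction of (i) to an estimate on return probabilities is the strategy of \cite{AK,ALP}. The new ingredient there is the estimate itself under a second moment, Theorem~\ref{thm:renewal}(ii). We do not obtain a complete classification of the walks with infinite variance.

\subsection{Structure of this work}
Section~\ref{sec:time} collects the facts on time change that we need. Section~\ref{sec:walks} represents a random walk as a time change of an i.i.d.\ sequence and estimates its renewal sequence. Section~\ref{sec:green} derives an invariant from the Green function. Section~\ref{sec:iso} treats isomorphism, and Section~\ref{sec:entropy} treats entropy.

\subsection{Notation}
We write $\NN=\{1,2,\ldots\}$, $\NN_0=\NN\cup\{0\}$, $x^\pm=\max(\pm x,0)$ and $\Delta^2w_n=w_{n+1}-2w_n+w_{n-1}$. The characteristic function of $\mu$ is $\hat\mu$. Shannon entropy is denoted by $H$. The Kolmogorov--Sinai entropy of a transformation $S$ on an invariant $\sigma$-algebra $\mathcal G$, taken for the normalized measure, is $h(S,\mathcal G)$. The relation $a\asymp b$ means that $a/b$ is bounded away from $0$ and $\infty$. Measure spaces are standard and $\sigma$-finite, and null sets are ignored.

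\section{Time change of measure preserving systems}
\label{sec:time}
This section fixes the terminology and recalls how a time change acts on an invariant measure. It ends with the criterion by which we recognize isomorphic systems.

\begin{definition}[Factors, isomorphism and similarity]
A \emph{system} $(\Omega,m,T)$ is an invertible, conservative, ergodic measure preserving transformation. A \emph{factor map with constant} $c\in(0,\infty)$ onto a system $(\Omega',m',T')$ is a measurable map $\pi$ with $\pi\circ T=T'\circ\pi$ and $m\circ\pi^{-1}=c\,m'$. An invertible factor map is an \emph{isomorphism}, and it is \emph{strict} if $c=1$. Two systems are \emph{similar} if they are factors of a common system.
\end{definition}

\begin{definition}[Random clock]
Let $(\Omega,m,T)$ be a system. A \emph{mass function} is a measurable $\alpha\colon\Omega\to\NN_0$ that does not vanish almost everywhere. Put
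\begin{align*}
\alpha_n\ =\ \sum_{k=0}^{n-1}\alpha\circ T^k
\qquad\text{and}\qquad
\tau(t)\ =\ \max\{n\ge0\mid\alpha_n\le t\}\,.
\end{align*}
We call $\tau$ the \emph{random clock}. Let $m_\alpha$ be the product of $m$ and counting measure on $\Omega_\alpha=\{(\omega,l)\mid 0\le l<\alpha(\omega)\}$. The \emph{time change} of $T$ by $\alpha$ is
\begin{align*}
T_\alpha(\omega,l)\ =\ \big(T^n\omega,\ l+1-\alpha_n(\omega)\big)\,,\qquad n=\tau(l+1)(\omega)\,.
\end{align*}
For $\alpha=\ind_D$ we write $T_D$. This is the first return map of $D$, and we denote the first return time by $\varphi_D$.
\end{definition}

The next lemma is the discrete counterpart of \cite[Theorem~3.7]{S}. It is classical, because $T_\alpha$ is the tower of height $\alpha$ over the first return map of $\{\alpha>0\}$; see \cite{Ka} and \cite[Section~1.5]{A97}.

\begin{lemma}[Invariant measure of the time change]\label{lem:kak}
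Let $(\Omega,m,T)$ be a system.
\begin{enumerate}
\item For every mass function, $(\Omega_\alpha,m_\alpha,T_\alpha)$ is a system, and $m_\alpha$ projects to $\alpha\dd m$.
\item If $m(D)>0$, then $(\omega,l)\mapsto T^l\omega$ is a strict isomorphism from the time change of $T_D$ by $\varphi_D$ onto $T$. In particular, for non-negative or integrable $g$,
\begin{align}\label{eq:kac}
\int_D\sum_{k=0}^{\varphi_D-1}g\circ T^k\dd m\ =\ \int_\Omega g\dd m\,.
\end{align}
\end{enumerate}
\end{lemma}

The map in (ii) is bijective and measure preserving whenever almost every orbit visits $D$ infinitely often in both time directions. In that case $T$ is a system as soon as $T_D$ is one.

\begin{definition}[Renewal sets and Bernoulli sets]\label{def:renewal}
Let $0<m(A)<\infty$. Put $\PP=m(\cdot\cap A)/m(A)$, $S=T_A$ and $R_k=\varphi_A\circ S^k$ for $k\in\ZZ$. We call $A$ a \emph{renewal set} if the $R_k$ are i.i.d.\ under $\PP$. Its \emph{return law}, \emph{renewal sequence} and \emph{Green function} are
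\begin{align*}
f(n)=\PP[R_0=n]\,,\qquad u_n=\PP[T^{-n}A]\,,\qquad
G(s)=\sum_{n\ge0}u_ne^{-sn}=\frac1{\EE[1-e^{-sR_0}]}\,.
\end{align*}
We call $A$ a \emph{Bernoulli set} if there is a map $e_0$ from $A$ to a standard Borel space such that the variables $e_k=e_0\circ S^k$ are i.i.d., have an atomless law and generate the $\sigma$-algebra of $A$, and $R_0$ is a function of $e_0$.
\end{definition}

\begin{remark}
Every Bernoulli set is a renewal set. The preimage of a renewal set under a factor map is a renewal set with the same return law. For an irreducible recurrent Markov chain on a countable set, started from its invariant measure, $\{X_0=x\}$ is a renewal set for every state $x$.
\end{remark}

\begin{lemma}[Recognizing isomorphic systems]\label{lem:rec}
If two systems have Bernoulli sets with the same renewal sequence, then they are isomorphic.
\end{lemma}
\begin{proof}
The renewal sequence determines $f$. Given $R_0=r$, the law of $e_0$ is atomless and hence isomorphic to Lebesgue measure on $[0,1]$. Applying these isomorphisms in every coordinate identifies $S$ with the shift of an i.i.d.\ sequence $(R_k,U_k)$ of law $f\otimes\mathrm{Leb}$. By Lemma~\ref{lem:kak}(ii), both systems are isomorphic to the time change of this shift by $R_0$.
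\end{proof}

\section{Random walks as time-changed i.i.d.\ sequences}
\label{sec:walks}
We now turn to the shift $T$ of the walk \eqref{eq:walk}. Two lemmas provide a Bernoulli set. The main result of the section, Theorem~\ref{thm:renewal}, describes its renewal sequence.

\begin{assumption}[Assumption on the random walk]\label{asu}
The walk is recurrent, $d\ge1$, and one of the following holds.
\begin{enumerate}
\item[(L)] The walk is an irreducible Markov chain on $\ZZ^d$. We denote its period by $p$.
\item[(D)] The law $\mu$ has a density $q$ on $\RR^d$ that is bounded away from zero on some ball. We put $p=1$.
\end{enumerate}
\end{assumption}

\begin{remark}[Assumption~\ref{asu}]
Recurrence forces $d\le2$, and it forces $\EE[Y_1]=0$ if the mean exists. Case (D) contains every recurrent L\'evy process with a continuous density at time one, observed at integer times. In this case the walk and its time reversal visit every set of positive Lebesgue measure infinitely often \cite[Chapter~3]{Re}.
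\end{remark}

In the lattice case the excursions from $0$ are i.i.d., but their law is purely atomic. Aaronson and Keane \cite{AK} deal with this through a relative isomorphism theorem. We give a short argument that needs only Ornstein's theorem \cite{O}: shifts of i.i.d.\ sequences over countable alphabets with the same entropy, finite or infinite, are isomorphic.

\begin{lemma}[Lattice case]\label{lem:lattice}
In case \textup{(L)}, the set $A=\{X_0=0\}$ is a Bernoulli set.
\end{lemma}
\begin{proof}
For $r$ with $f(r)>0$, let $\lambda_r$ be the law of the excursion $(X_0,\ldots,X_{R_0})$ given $R_0=r$.

\step{Step 1: Entropy of the excursions}
Fix $a\ne b$ in the support of $\mu$. Call $i\ge0$ \emph{free} if $R_0>2i$, $X_{2i}\notin\{-a,-b\}$ and $\{Y_{2i+1},Y_{2i+2}\}=\{a,b\}$. In this case $R_0\ge2i+2$. Exchanging the two steps at a free index gives an excursion with the same length, the same probability and the same free indices. If $N$ is the number of free indices, an excursion of length $r$ therefore has $\lambda_r$-mass at most $2^{-N}$. Hence
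\begin{align*}
H(\lambda_r)\ \ge\ n(r)\log2\,,\qquad n(r):=\big\lfloor\EE[N\mid R_0=r]\big\rfloor\,.
\end{align*}
By \eqref{eq:kac}, $\EE[R_0]=\infty$, and the expected number of visits to any given site before time $R_0$ is one. Thus
\begin{align*}
\EE[N]\ \ge\ 2\mu(a)\mu(b)\Big(\sum_{i\ge0}\PP[R_0>2i]-2\Big)\ =\ \infty\,,
\end{align*}
and so $\EE[n(R_0)]=\infty$.

\step{Step 2: One clock for each length}
Choose a law $\nu_r$ on $\NN$ with entropy $H(\lambda_r)-n(r)\log2$. By Ornstein's theorem there is an isomorphism $\Theta_r$ from the i.i.d.\ shift with marginal $\lambda_r$ to the one with marginal $\nu_r\otimes\mathrm{Unif}(\{0,1\}^{n(r)})$.

Given $(R_k)_{k\in\ZZ}$, the excursions of length $r$ form a two-sided i.i.d.\ list of law $\lambda_r$, and the lists for different $r$ are independent. The map $S$ shifts the $r$-th list if $R_0=r$ and fixes it otherwise. Apply $\Theta_r$ to the $r$-th list, for every $r$, and put the output symbols back in the places of the excursions. This map is invertible, commutes with $S$ and does not change $(R_k)$. Each index $k$ now carries a symbol $V_k$ of law $\nu_{R_k}$ and $n(R_k)$ fair bits, all conditionally independent given $(R_k)$.

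\step{Step 3: Spreading the bits}
Move the $l$-th bit at index $k$ to index $k+l$. Index $j$ receives a bit from $j-l$ exactly when $n(R_{j-l})\ge l$. For $l\ge1$ these events are independent, and their probabilities sum to $\EE[n(R_0)]=\infty$. So $j$ receives infinitely many bits. Ordered by $l$, they form an element $W_j$ of $\{0,1\}^\NN$. Given all $(R_k,V_k)$, the $W_j$ are independent and uniform, and $(R_k)$ determines where each bit came from. Therefore $e_k=(R_k,V_k,W_k)$ has the properties in Definition~\ref{def:renewal}.
\end{proof}

\begin{lemma}[Density case]\label{lem:density}
In case \textup{(D)} there are a Bernoulli set $A$ and a Schwartz function $\kappa_0$ with $\kappa_0(0)=m(A)$ such that
\begin{align*}
u_n\ =\ (2\pi)^{-d}\int_{\RR^d}\kappa_0(\theta)\,\hat\mu(\theta)^{n-1}\dd\theta\,,\qquad n\in\NN\,.
\end{align*}
\end{lemma}
\begin{proof}
We first add independent marks to the walk, and then use them to regenerate it.

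\step{Step 1: Adding marks}
Fix a Borel set $K$ with $0<\mu(K)<1$. Call $n$ a \emph{marker} if $Y_{n-1}\notin K$ and $Y_n,Y_{n+1}\in K$. Distinct markers are at least three apart. Condition on all indicators $\ind\{Y_n\in K\}$ and on the positions at all times that are not markers. The positions at the markers are then independent, and $X_n$ has a density proportional to
\begin{align*}
x\ \mapsto\ (q\ind_K)(x-X_{n-1})\,(q\ind_K)(X_{n+1}-x)\,.
\end{align*}
This law is atomless. It is therefore isomorphic to its product with Lebesgue measure on $[0,1]^j$, where $j$ is the distance to the next marker. The isomorphism can be chosen measurably in $(X_{n-1},X_{n+1},j)$, by passing to $[0,1]$ with Borel bijections and using distribution functions. Apply it at every marker $n$ to obtain a new position and marks $U_n,\ldots,U_{n+j-1}$. The data on which we conditioned do not change, so the map is invertible. It commutes with the shift. Hence $T$ is strictly isomorphic to the shift of $(X_n,U_n)_{n\in\ZZ}$, where the $U_n$ are i.i.d.\ uniform and independent of the walk. We work with this shift.

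\step{Step 2: Splitting}
We use Nummelin's splitting \cite{N}. Choose smooth, compactly supported $g_1,g_2\ge0$ with $\int g_1>0$, $\int g_2=1$ and $g_1(x)g_2(y)\le q(y-x)$. Put
\begin{align*}
r(x,y)=\frac{g_1(x)g_2(y)}{q(y-x)}\,,\qquad A=\{U_0<r(X_{-1},X_0)\}\,,
\end{align*}
with $0/0=0$. By recurrence, almost every orbit visits $A$ infinitely often in both directions. On $A$, the pair $(X_{-1},X_0)$ has density $g_1(x)g_2(y)$, so $m(A)=\int g_1$. Moreover, under $\PP$ the variable $\widetilde U_0=U_0/r(X_{-1},X_0)$ is uniform and independent of the walk and the other marks. Hence the sequence
\begin{align*}
(X_0,\widetilde U_0),\ (X_1,U_1),\ (X_2,U_2),\ \ldots
\end{align*}
is independent of $(X_n,U_n)_{n<0}$. It determines $\varphi_A$, and we let $e_0$ consist of its first $\varphi_A$ terms. The $e_k$ with $k<0$ are functions of $(X_n,U_n)_{n<0}$, so the stationary sequence $(e_k)$ is i.i.d. It generates, and its marginal law is atomless. Finally, $X_0$ has density $g_2$ under $\PP$ and $u_n=\EE[g_1(X_{n-1})]$. Fourier inversion gives the formula with $\kappa_0(\theta)=\hat g_1(-\theta)\hat g_2(\theta)$.
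\end{proof}

\begin{theorem}[Renewal sequence of a random walk]\label{thm:renewal}
Let the walk satisfy Assumption~\ref{asu}, and let $A$ be the Bernoulli set of Lemma~\ref{lem:lattice} or Lemma~\ref{lem:density}. Then $u_n=0$ unless $p$ divides $n$, and the following holds.
\begin{enumerate}
\item If $\EE|Y_1|^2=\infty$, then $u_n=o(n^{-d/2})$.
\item If $\EE|Y_1|^2<\infty$ and $\Sigma$ is the covariance matrix, then $w_n=(pn)^{d/2}u_{pn}$ satisfies, for some $n_0$,
\begin{align*}
w_n\ \to\ \frac{p\,m(A)}{\sqrt{(2\pi)^d\det\Sigma}}
\qquad\text{and}\qquad
\sum_{n\ge n_0}n\,|\Delta^2\log w_n|\ <\ \infty\,.
\end{align*}
\end{enumerate}
\end{theorem}
\begin{proof}
In case (L), $u_n$ is the mean of $\hat\mu^n$ over the torus. There are exactly $p$ points $\theta_0$ with $|\hat\mu(\theta_0)|=1$. At each of them $\hat\mu(\theta_0)^p=1$ and $\hat\mu(\theta_0+\theta)=\hat\mu(\theta_0)\hat\mu(\theta)$. In case (D), $|\hat\mu|$ is bounded away from $1$ outside every neighborhood of $0$. In both cases, for every small $\varepsilon>0$ there is $c>0$ such that
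\begin{align}\label{eq:fourier}
u_n\ =\ (2\pi)^{-d}\int_{|\theta|\le\varepsilon}\kappa(\theta)\hat\mu(\theta)^n\dd\theta+O(e^{-cn})\,,\qquad n\in p\NN\,.
\end{align}
Here $\kappa=p$ in case (L) and $\kappa=\kappa_0/\hat\mu$ in case (D), so that $\kappa(0)=p\,m(A)$. Since $0$ is isolated in $\{|\hat\mu|=1\}$, the difference $Z=Y_1-Y_2$ is not supported on a hyperplane.

\step{Proof of (i)}
Let $\Sigma_K=\EE[ZZ^{\top}\ind\{|Z|\le K\}]$. These matrices increase with $K$, are eventually positive definite, and have unbounded trace. So $\det\Sigma_K\to\infty$. For $|\theta|\le1/K$,
\begin{align*}
|\hat\mu(\theta)|^2\ =\ \EE[\cos(\theta\cdot Z)]\ \le\ \exp(-\theta^{\top}\Sigma_K\theta/4)\,.
\end{align*}
Taking $\varepsilon\le1/K$ in \eqref{eq:fourier} gives $\limsup n^{d/2}u_n\le C(\det\Sigma_K)^{-1/2}$, with $C$ independent of $K$. Let $K\to\infty$.

\step{Proof of (ii), Step 1: Reduction}
The matrix $\Sigma$ is positive definite. Take $\varepsilon$ so small that $\psi=-\log\hat\mu$ satisfies $\re\psi\ge c|\theta|^2$ and $|\psi|\le C|\theta|^2$ for $|\theta|\le\varepsilon$. For $t\ge1$ put
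\begin{align*}
g(t)=t^{d/2}\int_{|\theta|\le\varepsilon}e^{-t\psi}\dd\theta\,,\qquad
g_*(t)=t^{d/2}\int_{|\theta|\le\varepsilon}(\kappa-\kappa(0))\,e^{-t\psi}\dd\theta\,.
\end{align*}
Then $(2\pi)^dw_n=\kappa(0)g(pn)+g_*(pn)$ up to an exponentially small error. Since $\kappa-\kappa(0)=O(|\theta|)$, we have $g_*(t)=O(t^{-1/2})$ and $g_*''(t)=O(t^{-5/2})$. Dominated convergence gives $g(t)\to(2\pi)^{d/2}(\det\Sigma)^{-1/2}$, which proves the first claim. We will show that
\begin{align}\label{eq:goal}
\int_1^\infty t\,|g''(t)|\dd t\ <\ \infty\,.
\end{align}
This implies $\sum n|\Delta^2w_n|<\infty$. As $w_n$ converges, $|w_{n+1}-w_n|\le\sum_{k>n}|\Delta^2w_k|$, so the first differences are summable and of order $O(1/n)$. Hence $\sum n|w_{n+1}-w_n|^2<\infty$. The second claim follows, because for large $n$
\begin{align*}
|\Delta^2\log w_n|\ \le\ C\big(|\Delta^2w_n|+|w_{n+1}-w_n|^2+|w_n-w_{n-1}|^2\big)\,.
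\end{align*}

\step{Step 2: A single integration by parts}
Put $\chi(\theta)=\frac12\theta\cdot\nabla\psi(\theta)-\psi(\theta)$. The divergence theorem for the field $\theta e^{-t\psi(\theta)}$ gives
\begin{align*}
g'(t)\ =\ t^{d/2}\int_{|\theta|\le\varepsilon}\chi\,e^{-t\psi}\dd\theta
+\frac\varepsilon2\,t^{d/2-1}\int_{|\theta|=\varepsilon}e^{-t\psi}\dd\sigma\,,
\end{align*}
where $\sigma$ is surface measure. We differentiate this formula in $t$ without integrating by parts again, so that no second derivative of $\psi$ appears. For some $c'>0$ we obtain
\begin{align*}
t\,|g''(t)|\ \le\ Ct^{d/2}\int_{|\theta|\le\varepsilon}|\chi(\theta)|\,(1+t|\theta|^2)\,e^{-ct|\theta|^2}\dd\theta+Ce^{-c't}\,.
\end{align*}
Integrating over $t$ shows that \eqref{eq:goal} follows from
\begin{align}\label{eq:dini}
\int_{|\theta|\le\varepsilon}|\chi(\theta)|\,|\theta|^{-d-2}\dd\theta\ <\ \infty\,.
\end{align}

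\step{Step 3: The second moment}
The walk is centered, so $\psi_0:=1-\hat\mu$ equals $\EE[1-e^{i\theta\cdot Y_1}+i\theta\cdot Y_1]$. Both $\psi_0$ and $\theta\cdot\nabla\psi_0$ are $O(|\theta|^2)$. From $\psi=-\log(1-\psi_0)$ and $\nabla\psi=\nabla\psi_0/(1-\psi_0)$ we get
\begin{align*}
\chi(\theta)=\EE[k(\theta\cdot Y_1)]+O(|\theta|^4)\,,\qquad
k(y)=\frac{iy}2(1-e^{iy})-(1-e^{iy}+iy)\,.
\end{align*}
The quadratic terms in $k$ cancel, so $|k(y)|\le C\min(|y|^3,|y|)$. In polar coordinates,
\begin{align*}
\int_{\RR^d}\EE|k(\theta\cdot Y_1)|\,|\theta|^{-d-2}\dd\theta
\ \le\ C\,\EE|Y_1|^2\int_0^\infty\min(x^3,x)\,x^{-3}\dd x\ <\ \infty\,.
\end{align*}
This proves \eqref{eq:dini}.
\end{proof}

\section{Green functions under time change}
\label{sec:green}
Here we study the time change by $\ind_D$, where $D$ is an arbitrary subset of a renewal set $A$ with $m(D)>0$. The return times to $D$ need not be independent. We show that their Laplace transform still stays close to that of $R_0$, which leads to the invariant in Theorem~\ref{thm:green}.

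We keep the notation of Definition~\ref{def:renewal} and let $\ell$ be the return time to $D$ under $S$. Then $\varphi_D=R_0+\cdots+R_{\ell-1}$ on $D$, and $\int_D\ell\dd\PP=1$. For $\omega\in A$, the indices $k$ with $S^k\omega\in D$ cut $\ZZ$ into finite intervals, each beginning with such an index. We call them \emph{blocks}.

\begin{lemma}[Laplace transform of the new return time]\label{lem:laplace}
For $J\in\NN_0$, let $E_J$ be the event that the block containing $0$ has length in $[2^J,2^{J+1})$, and let $\delta_J=\PP[E_J]$. For $s>0$ put
\begin{align*}
\rho(s)\ =\ G(s)\int_D(1-e^{-s\varphi_D})\dd\PP\,.
\end{align*}
Then
\begin{align}\label{eq:laplace}
\Big|\rho(s)-\sum_{J\colon 2^J\le G(s)}\delta_J\Big|
\ \le\ 7\sum_{J\ge0}\delta_J^{1/4}\min\Big(\frac{2^J}{G(s)},\frac{G(s)}{2^J}\Big)^{1/4}.
\end{align}
\end{lemma}
\begin{proof}
Write $L=G(s)$ and $y_k=1-e^{-sR_k}$. The $y_k$ are i.i.d.\ in $[0,1]$ with mean $1/L$, so $Ly_k-1$ has mean zero and variance at most $L$. Put
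\begin{align*}
a_J=L\int_{D\cap E_J}\sum_{k=0}^{\ell-1}y_k\dd\PP\,,\qquad
b_J=L\int_{D\cap E_J}\Big(1-\prod_{k=0}^{\ell-1}(1-y_k)\Big)\dd\PP\,.
\end{align*}
By \eqref{eq:kac}, applied to $S$, we have $\sum_Ja_J=1$. Also $\sum_Jb_J=\rho(s)$ and $\sum_J\delta_J=1$. Fix $J$ and let $x=2^J/L$. We need three estimates.

First, $\PP[D\cap E_J]\le2^{-J}\delta_J$ by \eqref{eq:kac}, so $0\le b_J\le\delta_J/x$.

Second, the Bonferroni inequalities and \eqref{eq:kac} give
\begin{align*}
0\ \le\ a_J-b_J\ \le\ L\int_{D\cap E_J}\sum_{0\le k<l<\ell}y_ky_l\dd\PP
\ \le\ L\,\EE\Big[y_0\sum_{l=1}^{2^{J+1}}y_l\Big]\ =\ 2x\,.
\end{align*}

Third, again by \eqref{eq:kac}, $a_J-\delta_J$ is the integral over $E_J$ of the average of $Ly_k-1$ over the block containing $0$. On $E_J$ this average has modulus at most $2^{-J}(M_++M_-)$, where
\begin{align*}
M_+=\max_{n\le2^{J+1}}\Big|\sum_{k=0}^{n-1}(Ly_k-1)\Big|\,,\qquad
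M_-=\max_{n\le2^{J+1}}\Big|\sum_{k=1}^{n}(Ly_{-k}-1)\Big|\,.
\end{align*}
Doob's inequality gives $\|M_\pm\|_2\le2\sqrt{2^{J+1}L}$. By Cauchy--Schwarz, $|a_J-\delta_J|\le6\sqrt{\delta_J/x}$.

If $x>1$, the first and third estimates give $|a_J-b_J-\delta_J|\le7(\delta_J/x)^{1/4}$. If $x\le1$, then $a_J-b_J$ is bounded both by $2x$ and by $a_J\le7\sqrt{\delta_J/x}$. It is therefore bounded by the geometric mean of these bounds, which is at most $4(\delta_Jx)^{1/4}$. Summing over $J$ yields \eqref{eq:laplace}.
\end{proof}

\begin{theorem}[A similarity invariant]\label{thm:green}
Let $T$ and $T'$ be systems with renewal sets $A,A'$ and Green functions $G,G'$. Suppose that they are factors of a common system, with constants $c$ and $c'$. Then
\begin{align}\label{eq:ratio}
\lim_{s\downarrow0}\frac{G(s)}{G'(s)}\ =\ \frac{c\,m(A)}{c'\,m'(A')}\,.
\end{align}
Moreover, for every sequence $s_j\downarrow0$ with $G(s_j)\asymp2^j$,
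\begin{align}\label{eq:four}
\sum_j\Big|\frac{G(s_{j+1})}{G'(s_{j+1})}-\frac{G(s_j)}{G'(s_j)}\Big|^4\ <\ \infty\,.
\end{align}
\end{theorem}

\begin{remark}
The limit \eqref{eq:ratio} is a form of Aaronson's invariant \cite{A77}. The restriction \eqref{eq:four} on the way this limit is approached is the new part.
\end{remark}

\begin{proof}
Lift $A$ and $A'$ to the common system. The lifts are renewal sets of measures $c\,m(A)$ and $c'm'(A')$. By ergodicity we may shift the second lift so that the intersection $D$ of the two has positive measure. Let $\rho$ and $\rho'$ be the functions of Lemma~\ref{lem:laplace} for $D$ as a subset of the first and of the second lift. The return time $\varphi_D$ is the same in both, so
\begin{align}\label{eq:two}
\frac{G(s)}{G'(s)}\ =\ \frac{c\,m(A)}{c'\,m'(A')}\cdot\frac{\rho(s)}{\rho'(s)}\,.
\end{align}
As $s\downarrow0$ we have $G(s)\to\infty$. The right side of \eqref{eq:laplace} then tends to $0$, because $\delta_J\to0$. Thus $\rho(s)\to1$, likewise $\rho'(s)\to1$, and \eqref{eq:ratio} follows.

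By \eqref{eq:laplace}, $\rho(s_j)$ differs from a bounded monotone sequence by at most $C\sum_J\delta_J^{1/4}2^{-|J-j|/4}$. This error is fourth-power summable in $j$ by Young's inequality. So are, therefore, the increments of $\rho(s_j)$. The same holds for $\rho'(s_j)$, since $G'(s_j)\asymp2^j$ by \eqref{eq:ratio}. Both sequences tend to $1$, and \eqref{eq:two} gives \eqref{eq:four}.
\end{proof}

\section{Isomorphism of random walks}
\label{sec:iso}
The main result of this section is the classification in Theorem~\ref{thm:iso}. We begin with a lemma that constructs the two mass functions. The idea of matching renewal sequences by multiplying them with positive recurrent ones is taken from \cite{AK,ALP}. We include a proof in the form we need.

\begin{lemma}[Matching two clocks]\label{lem:match}
Let $T$ and $T'$ have Bernoulli sets whose renewal sequences $u,u'$ vanish outside $p\NN_0$ and are positive at all large multiples of $p$. Suppose that $z_n=\log(u_{pn}/u'_{pn})$ converges to a finite limit and that $\sum n|\Delta^2z_n|<\infty$, the sum being over large $n$. Then $T$ and $T'$ are isomorphic.
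\end{lemma}
\begin{proof}
Choose $n_0\in p\NN$ such that $u_n,u_n'>0$ for all multiples $n\ge n_0$ of $p$. For these $n$ put $r_n=\log(u_n/u_n')$. Put $r_n=0$ at the smaller multiples of $p$, and interpolate linearly in between. Then $r_0=0$, $r$ is bounded and $\sum k|\Delta^2r_k|<\infty$. It follows that
\begin{align*}
r_n\ =\ -\sum_{k\ge1}\min(n,k)\,\Delta^2r_k\,,
\end{align*}
since both sides are bounded, vanish at $0$ and have the same second differences. Define
\begin{align*}
v_n=\exp\Big(-\sum_{k\ge1}\min(n,k)(\Delta^2r_k)^-\Big)\,,\qquad
v_n'=\exp\Big(-\sum_{k\ge1}\min(n,k)(\Delta^2r_k)^+\Big)\,.
\end{align*}
Then
\begin{align}\label{eq:match}
u_nv_n\ =\ u_n'v_n'\qquad\text{for all } n\ge n_0\,.
\end{align}
Also $v_0=1$, $\lim v_n>0$, and $v_{k+1}/v_k$ is non-decreasing with limit $1$. The same holds for $v'$.

Let $A$ be the Bernoulli set of $T$, let $Z_n=\ind_A\circ T^n$, and let $(U_n)$ be i.i.d.\ uniform and independent of $(Z_n)$. For the shift of $(Z_n,U_n)_{n\in\ZZ}$, the set $\{Z_0=1\}$ is a Bernoulli set with renewal sequence $u$. By Lemma~\ref{lem:rec} we may assume that $T$ is this shift. From $U_n$ we extract a fair bit $\beta_n$ and an independent $\NN_0$-valued variable $\xi_n$ with distribution function $k\mapsto v_{k+1}/v_k$. Our mass function is the indicator of
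\begin{align*}
D\ =\ \{Z_0=1\}\cap\{\beta_0=1,\ \beta_{-k}=0\text{ for }0<k<n_0\}\cap\{\xi_{-k}\le k\text{ for all }k\ge0\}\,.
\end{align*}
Its measure is $m(Z_0=1)\,2^{-n_0}\lim v_n>0$.

A point of $D$ cannot return to $D$ at a time $0<n<n_0$, since $\beta_0=1$. It is in $D$ at a time $n\ge n_0$ if and only if
\begin{align*}
Z_n=1\,,\qquad \beta_n=1\,,\quad\beta_{n-k}=0\ \ (0<k<n_0)\,,\qquad\xi_{n-k}\le k\ \ (0\le k<n)\,,
\end{align*}
because the conditions on $\xi_{n-k}$ with $k\ge n$ hold already. Thus on $D$ the word $e_0=(Z_n,U_n)_{1\le n\le\varphi_D}$ is a function of the coordinates at positive times. Given $Z_0=1$, these are independent of the remaining coordinates, which determine $D$ and all $e_k=e_0\circ T_D^k$ with $k<0$. So the $e_k$ are i.i.d. They generate and have an atomless law. Hence $D$ is a Bernoulli set, and its renewal sequence is
\begin{align*}
2^{-n_0}u_nv_n\ind\{n\ge n_0\}\,,\qquad n\in\NN\,.
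\end{align*}
Carry out the same construction for $T'$ with $v'$. By \eqref{eq:match} the two renewal sequences agree, and Lemma~\ref{lem:rec} applies.
\end{proof}

\begin{theorem}[Classification of walks with finite variance]\label{thm:iso}
Let $T$ and $T'$ be the shifts of two walks satisfying Assumption~\ref{asu}, with dimensions $d,d'$ and periods $p,p'$. Suppose that the first walk has a finite covariance matrix $\Sigma$.
\begin{enumerate}
\item If the second walk has a finite covariance matrix $\Sigma'$, then $T$ and $T'$ are isomorphic if and only if $(d,p)=(d',p')$. They are strictly isomorphic if and only if, in addition, $\det\Sigma=\det\Sigma'$.
\item If the second walk has an infinite second moment and $d=d'$, then $T$ and $T'$ are not similar, and hence not isomorphic.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that both variances are finite and $(d,p)=(d',p')$. Then $\log(u_{pn}/u'_{pn})=\log w_n-\log w_n'$. By Theorem~\ref{thm:renewal}(ii) the hypotheses of Lemma~\ref{lem:match} hold, so $T$ and $T'$ are isomorphic.

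For the converse statements, Theorem~\ref{thm:renewal}(ii) gives, as $s\downarrow0$,
\begin{align*}
\frac{G(s)}{m(A)}\ \sim\ \frac{K_d(s)}{\sqrt{\det\Sigma}}\,,\qquad
K_1(s)=\frac1{\sqrt{2s}}\,,\qquad K_2(s)=\frac{\log(1/s)}{2\pi}\,.
\end{align*}
In the situation of (ii), Theorem~\ref{thm:renewal}(i) gives $G'(s)=o(K_d(s))$, so \eqref{eq:ratio} rules out similarity.

In the situation of (i), suppose that there is an isomorphism with constant $c$. Then $T$ is a common extension with constants $1$ and $c$, and \eqref{eq:ratio} forces $d=d'$ and $c^2=\det\Sigma/\det\Sigma'$. It remains to show that $p=p'$. By the first paragraph we may replace a walk of type (D) by the lazy simple random walk, so that both walks are of type (L). The $k$-step chain of the first walk has $\gcd(k,p)$ recurrent classes. Hence $T^k$ has $\gcd(k,p)$ ergodic components, and $p$ is the largest of these numbers. It is therefore an isomorphism invariant.
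\end{proof}

The walks in Theorem~\ref{thm:iso}(i) are those in the normal domain of attraction of a Gaussian law. The next result shows that other stable laws behave differently.

\begin{theorem}[Non-isomorphic walks with the same stable limit]\label{thm:stable}
Let $\gamma\in(1,2)$. There are symmetric, irreducible, aperiodic, recurrent walks on $\ZZ$ with step laws $\mu_t$, $t\in[0,\frac12]$, such that $\mu_t(k)\sim|k|^{-1-\gamma}/10$ as $|k|\to\infty$ for every $t$, and no two of their shifts are similar.
\end{theorem}
\begin{proof}
Put $\lambda=\pi(\gamma-1)/\log2$ and $\eta(x)=(\log(e+x))^{-1/4}$. For $k\ne0$ let
\begin{align*}
\mu_t(k)\ =\ \tfrac1{10}\,|k|^{-1-\gamma}\big(1+t\,\eta(|k|)\cos(\lambda\log|k|)\big)\,.
\end{align*}
These numbers are positive and sum to less than $\frac12$. Put the remaining mass at $0$. The walk has mean zero and is therefore recurrent. We will use that, for $z>0$,
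\begin{align}\label{eq:slow}
\frac{\eta(xz)}{\eta(x)}\le(1+|\log z|)^{1/4}
\qquad\text{and}\qquad
\lim_{x\to\infty}\frac{\eta(xz)}{\eta(x)}=1\,.
\end{align}

\step{Step 1: Characteristic functions}
We have $1-\hat\mu_t(\theta)=\frac15\sum_{k\ge1}F(k)$, where
\begin{align*}
F(x)=(1-\cos\theta x)\,x^{-1-\gamma}\big(1+t\,\eta(x)\cos(\lambda\log x)\big)\,.
\end{align*}
Since $|F(x)|\le C\theta^2x^{1-\gamma}$ and $|F'(x)|\le C\theta^2x^{-\gamma}$, the sum differs from $\int_0^\infty F$ by $O(\theta^2)$. For $0<\re z<2$,
\begin{align*}
\Lambda(z):=\int_0^\infty(1-\cos y)\,y^{-1-z}\dd y=\frac{\pi}{2\,\Gamma(1+z)\sin(\pi z/2)}\ \ne\ 0\,.
\end{align*}
Substitute $x=y/\theta$ and use \eqref{eq:slow} with dominated convergence. As $\theta\downarrow0$ this gives
\begin{align}\label{eq:char}
1-\hat\mu_t(\theta)\ =\ a\theta^\gamma\Big(1+\eta(1/\theta)\big(t\re(b\,\theta^{-i\lambda})+o(1)\big)\Big)\,,
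\end{align}
with $a=\Lambda(\gamma)/5$ and $b=\Lambda(\gamma-i\lambda)/\Lambda(\gamma)\ne0$. In particular, on $(0,\pi]$ we have $1-\hat\mu_t(\theta)\asymp\theta^\gamma$ and $|\hat\mu_t-\hat\mu_{t'}|(\theta)\le C\theta^\gamma\eta(1/\theta)$.

\step{Step 2: Green functions}
Let $G_t$ be the Green function of $\{X_0=0\}$, and define $r>0$ by $e^s-1=ar^\gamma$. Then
\begin{align*}
G_t(s)&=\frac{e^s}\pi\int_0^\pi\frac{\mathrm d\theta}{ar^\gamma+1-\hat\mu_t}\,,\\
G_t(s)-G_{t'}(s)&=\frac{e^s}\pi\int_0^\pi\frac{\hat\mu_t-\hat\mu_{t'}}{(ar^\gamma+1-\hat\mu_t)(ar^\gamma+1-\hat\mu_{t'})}\dd\theta\,.
\end{align*}
Substitute $\theta=ry$. By \eqref{eq:slow}, \eqref{eq:char} and dominated convergence, as $r\downarrow0$,
\begin{align*}
G_t(s)&\sim\frac{r^{1-\gamma}}{\pi a}\int_0^\infty\frac{\mathrm dy}{1+y^\gamma}\,,\\
G_t(s)-G_{t'}(s)&=\frac{r^{1-\gamma}\eta(1/r)}{\pi a}\Big((t'-t)\re\Big(b\,r^{-i\lambda}\int_0^\infty\frac{y^{\gamma-i\lambda}\dd y}{(1+y^\gamma)^2}\Big)+o(1)\Big)\,.
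\end{align*}
The last integral equals $\Gamma(1+z)\Gamma(1-z)/\gamma$ with $z=(1-i\lambda)/\gamma$, and is not zero. Hence there is a complex number $b_1\ne0$ with
\begin{align*}
\frac{G_t(s)}{G_{t'}(s)}\ =\ 1+\eta(1/r)\big((t'-t)\re(b_1r^{-i\lambda})+o(1)\big)\,.
\end{align*}

\step{Step 3: Conclusion}
Choose $r_0>0$ with $b_1r_0^{-i\lambda}=|b_1|$, let $r_j=r_02^{-j/(\gamma-1)}$, and let $s_j$ be the corresponding values of $s$. Then $G_t(s_j)\asymp2^j$ and $\eta(1/r_j)\asymp j^{-1/4}$. By the choice of $\lambda$, $\re(b_1r_j^{-i\lambda})=(-1)^j|b_1|$. For $t\ne t'$, the $j$-th term of \eqref{eq:four} is therefore of order $1/j$. The series diverges, and Theorem~\ref{thm:green} shows that the two shifts are not similar.
\end{proof}

\section{Entropy of factors}
\label{sec:entropy}
In this last section we show that a time change cannot remove the entropy of i.i.d.\ return times when this entropy is infinite. The general statement is Theorem~\ref{thm:entropy}, and Theorem~\ref{thm:planar} applies it to random walks.

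The \emph{Krengel entropy} of a system is $m(B)\,h(T_B)$, where $0<m(B)<\infty$. It does not depend on $B$ \cite{Kr}. We use three standard facts about an invertible ergodic transformation $S$ of a probability space; see \cite{Ab,Ro}. In them, $\mathcal G$ is an invariant $\sigma$-algebra.
\begin{enumerate}
\item[(E1)] Entropy is subadditive under joins of invariant $\sigma$-algebras. If $D\in\mathcal G$ and $\PP[D]>0$, then $h(S,\mathcal G)=\PP[D]\,h(S_D,\mathcal G\cap D)$ (Abramov's formula).
\item[(E2)] If $h(S,\mathcal G)<\infty$, then $\mathcal G$ is generated by the iterates of a discrete random variable of finite Shannon entropy (Rokhlin's generator theorem).
\item[(E3)] Let $V$ and $W$ be discrete with finite Shannon entropy. If $V$ is measurable with respect to $\mathcal G\vee\sigma(W\circ S^k,k\in\ZZ)$, then
\begin{align*}
\lim_{n\to\infty}\frac1nH(V,V\circ S,\ldots,V\circ S^{n-1}\mid\mathcal G)\ \le\ H(W\mid\mathcal G)\,.
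\end{align*}
\end{enumerate}

\begin{theorem}[Existence of factors with finite entropy]\label{thm:entropy}
Let $T$ be a system with a renewal set $A$ of return law $f$, for example the shift of an irreducible recurrent Markov chain. The following are equivalent.
\begin{enumerate}
\item $H(f)<\infty$.
\item $T$ is quasi-finite.
\item $T$ has a factor of finite Krengel entropy.
\item $T$ is similar to a system of finite Krengel entropy.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications (i)$\Rightarrow$(ii) and (iii)$\Rightarrow$(iv) are immediate. Suppose that $\varphi_B$ has finite entropy on $B$. In the factor $\omega\mapsto(\ind_B(T^n\omega))_{n\in\ZZ}$, the first return map of $B$ is generated by $\varphi_B$. This gives (ii)$\Rightarrow$(iii).

Now assume (iv). Passing to the common extension, we may assume that $T$ itself has a factor of finite Krengel entropy. Let $\mathcal C$ be the corresponding $\sigma$-algebra. Since $\mathcal C$ is $\sigma$-finite, there is $B\in\mathcal C$ of finite measure such that $D=A\cap B$ has positive measure. We use $S=T_A$, the return time $\ell$ and the blocks as in Section~\ref{sec:green}. Put $I_k=-\log f(R_k)$, so that $H(f)=\EE[I_0]$.

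\step{Step 1: From the clock of $B$ to the clock of $A$}
Let $\mathcal C_1$ be the $T_B$-invariant $\sigma$-algebra generated by $\mathcal C\cap B$ and $D$. Then $h(T_B,\mathcal C_1)\le h(T_B,\mathcal C\cap B)+\log2<\infty$. By (E1), $h(T_D,\mathcal C_1\cap D)<\infty$. The function $\varphi_D$ is the sum of the $\varphi_B\circ T_B^k$ up to the first return to $D$, so it is measurable with respect to $\mathcal C_1\cap D$. The function $\ell$ is integrable on $D$ and hence has finite Shannon entropy. Thus the pair $(\ell,\varphi_D)$ generates a factor of $T_D$ of finite entropy.

Let $\mathcal G$ be the $S$-invariant $\sigma$-algebra generated by $\varphi_D\ind_D$. It contains $D$, and $\mathcal G\cap D$ is the factor just described. By (E1) again, $h(S,\mathcal G)<\infty$. Note that $\mathcal G$ determines the blocks and the sum of the $R_k$ over each block.

\step{Step 2: Recovering one return time in each block}
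In each block select the first index at which $I_k$ is maximal. Let $D^*\subset A$ be the event that $0$ is selected. We claim that
\begin{align}\label{eq:max}
\int_D\max_{0\le k<\ell}I_k\dd\PP\ =\ \EE[I_0\ind_{D^*}]\ <\ \infty\,.
\end{align}
The equality is \eqref{eq:kac}. Let $\zeta$ be the pair formed by $\ind_{D^*}$ and a generator of $\mathcal G$ as in (E2). Then $H(\zeta)<\infty$.

Fix $M$ with $F_M=\PP[R_0\le M]>0$. Let $\mathcal H$ be the $\sigma$-algebra generated by all $R_k\ind\{R_k>M\}$, and put
\begin{align*}
V=R_0\ind\{R_0\le M\}\,,\qquad V'=V\ind_{A\setminus D^*}\,,\qquad
J_M=\ind\{R_0\le M\}\log\frac{F_M}{f(R_0)}\,.
\end{align*}
Given $\mathcal H$, the $R_k$ that do not exceed $M$ are independent with law $f/F_M$ on $\{1,\ldots,M\}$. Hence $H(V,\ldots,V\circ S^{n-1}\mid\mathcal H)=n\,\EE[J_M]$.

The $\sigma$-algebra $\mathcal H$ and the iterates of $(\zeta,V')$ determine which indices are selected, the values $R_k$ at all other indices, and the block sums. Each block has exactly one selected index, so they determine every $R_k$. By (E3),
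\begin{align*}
\EE[J_M]\ \le\ H(\zeta)+H(V'\mid\sigma(\zeta)\vee\mathcal H)\ \le\ H(\zeta)+H(V'\mid\ind_E)\,,
\end{align*}
where $E=\{R_0\le M\}\setminus D^*$. We have $V'=0$ outside $E$ and $V'=R_0$ on $E$. Gibbs' inequality on $E$, with reference law $f/F_M$, gives $H(V'\mid\ind_E)\le\EE[J_M\ind_{A\setminus D^*}]$. Since $\EE[J_M]$ is finite, we conclude that $\EE[J_M\ind_{D^*}]\le H(\zeta)$. As $M\to\infty$, $J_M$ increases to $I_0$, and \eqref{eq:max} follows.

\step{Step 3: Large values fall into different blocks}
If $I_0$ is bounded, there is nothing left to prove. Otherwise $q_t=\PP[I_0>t]$ is positive and tends to $0$. For large $t$ let $L=\lfloor1/(2q_t)\rfloor$ and
\begin{align*}
Q\ =\ \{I_0>t,\ I_1\le t,\ \ldots,\ I_L\le t\}\,.
\end{align*}
By independence, $\PP[Q]\ge q_t(1-Lq_t)\ge q_t/2$. Successive visits to $Q$ are more than $L$ apart. So a block of length $\ell$ contains at most $1+(\ell/L)\ind\{\ell>L\}$ of them, and it contains none unless some $I_k$ in it exceeds $t$. By \eqref{eq:kac},
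\begin{align*}
\frac{q_t}2\ \le\ \PP\Big[D\cap\Big\{\max_{0\le k<\ell}I_k>t\Big\}\Big]+\frac1L\int_{D\cap\{\ell>L\}}\ell\dd\PP\,.
\end{align*}
The last term is $o(q_t)$, because $1/L\le4q_t$ and $\ell$ is integrable on $D$. For large $t$ the first term on the right is therefore at least $q_t/4$. Integrating over $t$ and using \eqref{eq:max}, we obtain $H(f)=\int_0^\infty q_t\dd t<\infty$.
\end{proof}

\begin{theorem}[Random walks without factors of finite entropy]\label{thm:planar}
Let a walk satisfy Assumption~\ref{asu}, and let $A$ be as in Theorem~\ref{thm:renewal}. The conditions of Theorem~\ref{thm:entropy} hold if and only if
\begin{align}\label{eq:test}
\int_0^1\frac{\mathrm ds}{s\,G(s)}\ <\ \infty\,.
\end{align}
They fail whenever $d=2$. In particular, the simple random walk on $\ZZ^2$ and planar Brownian motion observed at integer times are not quasi-finite, and all their factors have infinite Krengel entropy.
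\end{theorem}
\begin{proof}
By Theorem~\ref{thm:renewal}, $f(n)\le u_n\le Cn^{-d/2}$. Together with Gibbs' inequality for the weights $6/(\pi^2n^2)$, this gives
\begin{align*}
\frac d2\,\EE[\log R_0]-\log C\ \le\ H(f)\ \le\ 2\,\EE[\log R_0]+\log\frac{\pi^2}6\,.
\end{align*}
So $H(f)$ is finite if and only if $\EE[\log R_0]$ is finite. We have $\int_0^1(1-e^{-sn})s^{-1}\dd s=\log n+O(1)$ uniformly in $n\in\NN$, and $1/G(s)=\EE[1-e^{-sR_0}]$. Hence the latter condition is equivalent to \eqref{eq:test}. If $d=2$, then $G(s)\le C\log(2/s)$ on $(0,1]$, and the integral in \eqref{eq:test} diverges.
\end{proof}

\begin{remark}
Finiteness of $\EE[\log R_0]$ is the log-lower boundedness of Aaronson and Park \cite{AP}. They showed that it is sufficient for quasi-finiteness, that it fails for the simple random walk on $\ZZ^2$, and that it is not necessary for general Markov shifts. Theorem~\ref{thm:planar} shows that for random walks it is necessary.
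\end{remark}

\end{document}
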